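\documentclass[11pt]{amsart}
\usepackage[margin=3.1cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{float}
\usepackage[colorlinks=true,linkcolor=black,urlcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}

\title[A dimension-free gap and the volume sphere theorem]{A dimension-free gap for non-collapsed Ricci solitons and the volume sphere theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
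We prove that there is an absolute constant $\eps_0>0$ such that every complete non-flat steady or shrinking gradient Ricci soliton, of any dimension, has Perelman entropy less than $-\eps_0$. We also remove the dependence on dimension from the volume pinching theorems of Perelman and Cheeger--Colding. A complete manifold with $\Ric\geq 0$ and asymptotic volume ratio at least $e^{-\eps_0}$ is diffeomorphic to $\R^n$, and a closed manifold with $\Ric\geq n-1$ and volume at least $e^{-\eps_0}\vol(\Sp^n)$ is diffeomorphic to $\Sp^n$. In both cases, if the metric is Einstein, it is the standard one.
\end{abstract}

\maketitle

\section{Introduction}

Shrinking and steady Ricci solitons are the basic models for singularities of the Ricci flow, and by \cite{Per02} only non-collapsed ones can occur. The degree of non-collapsing of $(M^n,g)$ is measured by Perelman's entropy
\begin{equation*}
\nu(g)=\inf\left\{\int_M\left(\tau(4|\nabla w|^2+Rw^2)-w^2\log w^2\right)-\frac n2\log(4\pi\tau)-n\right\},
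\end{equation*}
where $\tau>0$, $w\in C_c^\infty(M)$ and $\int w^2=1$. This number is scale-invariant and non-positive, and it vanishes on $\R^n$. On a shrinking soliton, $e^{\nu}$ is the Gaussian density \cite{LW20}. On a Ricci-flat manifold of Euclidean volume growth, it is the asymptotic volume ratio $\theta=\lim_{r\to\infty}\vol B(x,r)/\omega_nr^n$; see \cite{BKT24}.

High dimensions carry many non-collapsed models. B\"ohm \cite{Boh99} found asymptotically conical (AC) Ricci-flat metrics on $\R^{p+1}\times\Sp^q$. Appleton \cite{App17} constructed steady solitons on complex line bundles, now known to be unique within their ansatz \cite{DW26,Law26}. Chi \cite{Chi24} found infinitely many more, together with AC Ricci-flat metrics, on line bundles over $\mathbb{CP}^{2m+1}$. A compact irreducible shrinking soliton that is neither K\"ahler nor Einstein appears in \cite{BW26}. No classification is in sight.

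What is known in general is that Euclidean space is isolated. In each dimension there is a gap between $\R^n$ and all other Ricci-flat manifolds \cite{And90}, and between $\R^n$ and all other shrinking solitons and ancient flows \cite{Yok09}. Gaps of this kind underlie the regularity theory of Einstein metrics and of the Ricci flow \cite{CC97,HN14,Bam20,Wan20}. Their topological counterparts say that almost maximal volume under a lower Ricci bound forces the topology \cite{Per94}, and even the smooth structure \cite{CC97}, of $\R^n$ or $\Sp^n$. All of these thresholds depend on $n$. Most come from compactness arguments, and the explicit ones in \cite{Mun10} degenerate as $n$ grows. This leaves open whether non-trivial examples of growing dimension can approach the Euclidean value.

In this article, we show that they cannot. To our knowledge, no dimension-independent threshold was known in any of the three theorems below. All manifolds are connected and of dimension $n\geq2$, and $\eps_0>0$ and $C_0$ are absolute constants.

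\begin{theorem}\label{thm_1}
The following hold in every dimension.
\begin{enumerate}
\item Let $g(t)$, $t\in[0,T]$, be a complete Ricci flow of bounded curvature. If $\nu(g(t))\geq-\eps\geq-\eps_0$ for all $t$, then $|\Rm|\leq C_0\sqrt{\eps}/t$.
\item Every complete non-flat steady or shrinking gradient Ricci soliton has $\nu<-\eps_0$.
\end{enumerate}
\end{theorem}

Here $|\Rm|$ is the full Hilbert--Schmidt norm, and (2) needs no curvature bound. The next two theorems assume only an inequality on the Ricci curvature.

\begin{theorem}\label{thm_2}
Let $M^n$ be complete with $\Ric\geq0$ and $\theta\geq e^{-\eps_0}$. Then
\begin{enumerate}
\item there is a diffeomorphism $M\to\R^n$ whose components are harmonic;
\item if $M$ is Ricci-flat, it is isometric to $\R^n$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm_3}
Let $N^n$ be closed with $\Ric\geq n-1$ and $\vol(N)\geq e^{-\eps_0}\vol(\Sp^n)$. Then
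\begin{enumerate}
\item $N$ is diffeomorphic to the standard sphere;
\item if $\Ric=n-1$, then $N$ is isometric to $\Sp^n$.
\end{enumerate}
\end{theorem}

Table \ref{tab_1} places these results beside the earlier ones.

\begin{table}[H]
\centering\footnotesize
\begin{tabular}{l l| l l}
Class & Conclusion & Threshold depending on $n$ & Absolute threshold\\
\hline\hline
Ricci flow & curvature bound & \cite{Per02,HN14,Bam20,Wan20} & Theorem \ref{thm_1} (1)\\
Ricci soliton & flat & \cite{Yok09,LW20} & Theorem \ref{thm_1} (2)\\
\hline
$\Ric\geq0$ & diffeomorphic to $\R^n$ & \cite{CC97}, after \cite{Per94} & Theorem \ref{thm_2} (1)\\
$\Ric=0$ & flat & \cite{And90} & Theorem \ref{thm_2} (2)\\
\hline
$\Ric\geq n-1$ & diffeomorphic to $\Sp^n$ & \cite{CC97}, after \cite{Per94} & Theorem \ref{thm_3} (1)\\
$\Ric=n-1$ & round & \cite{And90} & Theorem \ref{thm_3} (2)\\
\hline
\end{tabular}
\caption{}\label{tab_1}
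\end{table}

The theorems are optimal up to the value of $\eps_0$. By Stirling's formula, the Gaussian density $\vol(\Sp^n)\left(\frac{n-1}{2\pi e}\right)^{n/2}$ of the round sphere tends to $\sqrt{2/e}$. Densities multiply under products, so the Einstein metric on $\Sp^p\times\Sp^p$ with $\Ric=2p-1$ has volume $(\sqrt{2/e}+o(1))\vol(\Sp^{2p})$. B\"ohm's metrics on $\R^{p+1}\times\Sp^p$ are asymptotic to the cones over these products. Hence $e^{-\eps_0}$ cannot be replaced by any number below $\sqrt{2/e}\approx0.858$ in any of the theorems. We do not determine the sharp value. Our proof of the two diffeomorphism statements gives $\eps_0=10^{-176}$, with no attempt at economy. For topologically non-trivial area-minimizing hypercones, a sharp dimension-free density bound is due to Ilmanen and White \cite{IW15}.

Several ingredients come from earlier work. Three-circle inequalities were used to construct harmonic functions in \cite{Din04}. The principle that a gap in the growth rates makes harmonic functions non-degenerate is that of the transformation theorem in \cite{CJN21}, and eigenfunctions were shown to give diffeomorphisms to the sphere in \cite{WZ23}. In those works the dimension is fixed and the estimates rest on Gromov--Hausdorff approximation. Our substitute for that approximation combines the Li--Yau inequality \cite{LY86}, Ni's entropy \cite{Ni04}, Bismut's damped transport \cite{Bis84}, and F\"ollmer's relation between entropy and drift \cite{Fol85,Leh13}. The last of these was used for dimension-free stability in Gaussian space in \cite{ELS20}.

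The argument is organized as follows. Section \ref{sec_2} collects the facts we need about heat equations. Section \ref{sec_3} shows that, below the curvature scale, the failure of a heat kernel to be a soliton potential controls the full curvature tensor. This yields all the rigidity statements.

The main step is in Section \ref{sec_4}. We show that a typical Brownian bridge on $M$, once rolled onto $\R^n$, is close in total variation to a Euclidean bridge, with an error that depends only on $\theta$. This gives a three-scale inequality for the heat semigroup and for its adjoint. In Section \ref{sec_5}, the adjoint inequality produces $n$ harmonic functions of slow growth, and the direct inequality shows that they are coordinates.

\section{Heat equations}\label{sec_2}

The letters $C$ and $c$ denote positive absolute constants. Constants written $C_n$ may depend on $n$ and $\theta$. They are used only for integrability and convergence, and they never affect $\eps_0$.

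All tensor norms are Hilbert--Schmidt norms. We write $T_1*T_2$ for a linear combination, with an absolutely bounded number of terms and coefficients, of contractions of $T_1\otimes T_2$ \emph{in which each contracted pair has one index from each factor}. Then $|T_1*T_2|\leq C|T_1||T_2|$. A trace within one factor could cost $\sqrt n$ and is not allowed. Our signs are fixed by $[\nabla_i,\nabla_j]T_k=R_{ijkl}T_l$ and $R_{jl}=R_{ijil}$.

\subsection{Ricci flows}
Let $D_t$ be the time derivative in evolving orthonormal frames, and put $\Box=D_t-\Delta$. Then $\Box\Rm=\Rm*\Rm$ by \cite{Ham86}. For a $1$-form $T$,
\begin{align*}
[D_t,\nabla_i]T_j&=R_{il}\nabla_lT_j+(\nabla_jR_{il}-\nabla_lR_{ij})T_l,\\
[\Delta,\nabla_i]T_j&=R_{il}\nabla_lT_j+(\nabla_jR_{il}-\nabla_lR_{ij})T_l+2R_{kijl}\nabla_kT_l.
\end{align*}
For a general tensor, the terms after the first occur once for each index. All Ricci terms therefore cancel, and $\Box\nabla T=\nabla\Box T+\Rm*\nabla T$; compare \cite{Kot14}. Thus $\phi_j=|\nabla^j\Rm|^2$ satisfy
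\begin{equation}\label{eqn_phi}
\begin{gathered}
\Box\phi_0\leq-2\phi_1+C\phi_0^{3/2},\qquad \Box\phi_1\leq-2\phi_2+C\phi_0^{1/2}\phi_1,\\
\Box\phi_2\leq C\phi_0^{1/2}\phi_2+C\phi_1\phi_2^{1/2}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem_shi}
There is an absolute $C_1\geq1$ such that a complete Ricci flow with $|\Rm|\leq K$ on $[t_0/2,t_0]$ satisfies $|\nabla^j\Rm|\leq KL^{j/2}$ on $[3t_0/4,t_0]$ for $j\leq2$, where $L=C_1(K+1/t_0)$.
\end{lemma}
\begin{proof}
Take an interval of length $\frac18(K+1/t_0)^{-1}$ ending at the given time, and measure time $s$ from its left end. The $\phi_j$ are bounded there by \cite{Shi89}, so the maximum principle applies. Since $Ks\leq1$, \eqref{eqn_phi} gives $\Box(s\phi_1+C'\phi_0)\leq CK^3$ for a large absolute $C'$. Hence $s\phi_1\leq CK^2$, and so $s^2\phi_1\phi_2^{1/2}\leq s\phi_2+CK^3$. It follows that $\Box(s^2\phi_2+C's\phi_1+C''\phi_0)\leq CK^3$ for suitable absolute $C',C''$. Hence $s^2\phi_2\leq CK^2$.
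\end{proof}

Consider a complete flow of bounded curvature. Let $\mu_\tau=(4\pi\tau)^{-n/2}e^{-f}\vol$ be the conjugate heat kernel measure based at $(x,t_0)$, taken at time $t_0-\tau$. Perelman's entropy formula \cite{Per02,CTY11} gives
\begin{equation}\label{eqn_perelman}
\int_0^{\tau_0}2\tau\int_M\left|\Ric+\nabla^2f-\frac g{2\tau}\right|^2d\mu_\tau\,d\tau\leq-\nu(g(t_0-\tau_0)).
\end{equation}

\subsection{Non-negative Ricci curvature}
We call $M^n$ \emph{admissible} if it is a complete manifold with $\Ric\geq0$ and $\theta>0$, or if $n\geq3$ and it is the metric cone over a closed manifold $N^{n-1}$ with $\Ric\geq n-2$. In the second case $\theta=\vol(N)/\vol(\Sp^{n-1})$. We write $M^\circ$ for the smooth part, where $\Ric\geq0$, and we set
\[
\eps=-\log\theta.
\]
Admissible spaces are $\mathrm{RCD}(0,n)$ spaces; for cones see \cite{Ket15}. Let $P_t=e^{t\Delta/2}$, with kernel $p_t$, and let $\mu_{x,t}$ be the probability measure $p_t(x,\cdot)\vol$. We use the following known facts.

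\begin{enumerate}
\item \emph{Gaussian bounds} \cite{LY86,JLZ16,Dav97}. With $d=d(y,z)$,
\begin{equation}\label{eqn_gauss}
p_t(y,z)\geq C_n^{-1}t^{-\frac n2}e^{-\frac{3d^2}{5t}},\qquad p_t+\sqrt t\,|\nabla p_t|+t|\partial_tp_t|\leq C_nt^{-\frac n2}e^{-\frac{2d^2}{5t}}.
\end{equation}
By the Cauchy--Schwarz inequality, on $B(x,\sqrt t)$ and for $0\leq s\leq t/2$,
\begin{equation}\label{eqn_pointwise}
|P_{t-s}u|+\sqrt t\,|\nabla P_{t-s}u|+t|\partial_sP_{t-s}u|\leq C_n\|u\|_{L^2(\mu_{x,t})}.
\end{equation}

\item \emph{Convergence} \cite{CC97,AHT18}. If rescalings of $M$ converge in the pointed Gromov--Hausdorff sense, then their volume measures and heat kernels converge. The bounds in (1), and this convergence statement, hold for the limit spaces as well.

\item \emph{The Li--Yau inequality} \cite{LY86,Jia15}. For $y,z\in M^\circ$,
\begin{equation}\label{eqn_liyau}
q_t(y,z):=n+t\Delta_y\log p_t(y,z)\geq0.
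\end{equation}

\item \emph{Entropy bounds} \cite{Ni04}. For $x\in M^\circ$,
\begin{equation}\label{eqn_entropy}
0\leq\int\log p_t(x,\cdot)\,d\mu_{x,t}+\frac n2\log(2\pi et)\leq\eps.
\end{equation}
The proof covers cones. The middle term is scale-invariant, and it is non-decreasing in $t$ by (3). By (1) and (2), its limits as $t\to0$ and $t\to\infty$ are its values on $\R^n$ and at the vertex of a tangent cone at infinity. The heat kernel from that vertex is $\theta^{-1}(2\pi t)^{-n/2}e^{-r^2/2t}$, so the limits are $0$ and $\eps$.

\item \emph{Hypercontractivity} \cite[\S5.5]{BGL14}. If $1<a<b<\infty$ and $(b-1)s\leq(a-1)t$, then
\begin{equation}\label{eqn_hyper}
\|P_{t-s}u\|_{L^b(\mu_{x,s})}\leq\|u\|_{L^a(\mu_{x,t})}.
\end{equation}
This is a consequence of $|\nabla P_tu|\leq P_t|\nabla u|$, which holds on cones by \cite{Sav14}.
\end{enumerate}

\section{Local Analysis}\label{sec_3}

On a gradient soliton, the weighted divergence of $\Rm$ vanishes. The next lemma is a quantitative use of this familiar identity.

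\begin{lemma}\label{lem_curv}
Let $\mu=e^{-f}\vol$ be a smooth probability measure on a Riemannian manifold, let $t>0$, and put $S=\Ric+\nabla^2f-g/t$. Let $\chi$ be a smooth function such that closed bounded subsets of $\operatorname{supp}\chi$ are compact. Suppose that $0<K\leq L\leq1/t$, and that
\[
|\nabla^j\Rm|\leq KL^{j/2},\qquad|\nabla^j\chi|\leq L^{j/2}\qquad(j=0,1,2)
\]
on $\operatorname{supp}\chi$. Then
\[
\int\chi^2|\Rm|^2d\mu\leq CK\left(\|S\|_{L^2(\mu)}+KLt\right).
\]
\end{lemma}
\begin{proof}
Scale so that $t=1$. All norms refer to $\mu$, and we write $\|\cdot\|$ for the $L^2$ norm. Put $\sigma=\|S\|$. We may assume $\sigma\leq1$, since otherwise the claim is trivial.

For a tensor $T_{i\alpha}$ of rank at most five, where $\alpha$ is a multi-index, the adjoint of $\nabla$ is $(\delta T)_\alpha=\nabla_if\,T_{i\alpha}-\nabla_iT_{i\alpha}$. Put $T'_{im\alpha}=\nabla_mT_{i\alpha}$. Commuting derivatives gives
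\begin{equation}\label{eqn_commute}
\nabla_m(\delta T)_\alpha=T_{m\alpha}+S_{mi}T_{i\alpha}+(\delta T')_{m\alpha}+(\Rm*T)_{m\alpha}.
\end{equation}
The only Ricci term has been absorbed in $S$. Suppose $T$ is supported in $\operatorname{supp}\chi$. Pairing \eqref{eqn_commute} with $T$ and integrating by parts, we obtain
\begin{equation}\label{eqn_delta}
\left|\,\|\delta T\|^2-\|T\|^2\right|\leq\sigma\|T\|_4^2+\|\nabla T\|^2+CK\|T\|^2.
\end{equation}
This holds first for compactly supported $T$. It extends to $T\in L^4$ with $\nabla T\in L^2$ by using cutoffs $\zeta\nearrow1$ with $\sup|\nabla\zeta|\to0$.

Now let $T=\chi\Rm$ and $D=\delta T$. Applying \eqref{eqn_delta} to $T$ and to $T'$ gives
\begin{equation}\label{eqn_TD}
\|T\|^2\leq\|D\|^2+K^2\sigma+CK^2L,\qquad\|D\|+\|\delta T'\|\leq CK.
\end{equation}
Then $\|\nabla D\|\leq CK$ by \eqref{eqn_commute}. Moreover,
\[
\|\zeta D\|_4^4=\int\langle T,\nabla(\zeta^4|D|^2D)\rangle\,d\mu\leq3K\|\zeta D\|_4^2\|\nabla D\|+4K\|\zeta D\|_4^3\sup|\nabla\zeta|,
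\]
so $\|D\|_4\leq CK$. Therefore \eqref{eqn_delta} applies to $G_{klj}=\chi D_{jkl}$ and gives $\|\delta G\|\leq CK$.

By the second Bianchi identity, $(\delta\Rm)_{jkl}=\nabla_lS_{kj}-\nabla_kS_{lj}$. Also $|D-\chi\,\delta\Rm|\leq K\sqrt L$. Hence
\[
\|D\|^2\leq-2\int\langle S,\delta G\rangle\,d\mu+K\sqrt L\,\|D\|.
\]
Thus $\|D\|^2\leq CK\sigma+K^2L$, and \eqref{eqn_TD} finishes the proof.
\end{proof}

\begin{proposition}\label{prop_flow}
Let $g(t)$, $t\in[0,T]$, be a complete Ricci flow of bounded curvature with $\nu(g(t))\geq-\eps$ for all $t$. Then $\Lambda=\sup t|\Rm|$ satisfies $\Lambda/(1+\Lambda)\leq C\sqrt\eps$.
\end{proposition}
\begin{proof}
Assume $\Lambda>0$. Choose $(x,t_0)$ with $t_0|\Rm|(x,t_0)\geq\Lambda/2$, and put $K=2\Lambda/t_0$. Then $|\Rm|\leq K$ on $[t_0/2,t_0]$ and $|\Rm|(x,t_0)\geq K/4$. Let $L$ be as in Lemma \ref{lem_shi}, and let $\tau\leq1/(4L)$. We use the first inequality in \eqref{eqn_phi}, and then Lemma \ref{lem_curv} with $\chi=1$ and $t=2\tau$. This gives
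\[
\frac{K^2}{16}\leq\int|\Rm|^2d\mu_\tau+CK^3\tau\leq CK\left\|\Ric+\nabla^2f-\frac g{2\tau}\right\|_{L^2(\mu_\tau)}+CK^2L\tau.
\]
The norm on the right is therefore at least $cK$ for $\tau\leq c/L$. By \eqref{eqn_perelman}, $\eps\geq c(K/L)^2$. Since $K/L=2\Lambda/(C_1(2\Lambda+1))$, the claim follows.
\end{proof}

A Ricci-flat cone has unbounded curvature unless it is flat, so it needs a separate argument.

\begin{proposition}\label{prop_cone}
There is an absolute $t_1>0$ with the following property. If an admissible cone $M$ is Ricci-flat but not flat, then some $x\in M^\circ$ satisfies
\[
\int\left|g+t\nabla^2\log p_t(x,\cdot)\right|^2d\mu_{x,t}\geq ct^2\qquad\text{for }0<t\leq t_1.
\]
\end{proposition}
\begin{proof}
Let $\mathsf W$ be the difference between the curvature tensor of the link $N$ and that of constant curvature one. On the cone, $|\Rm|=|\mathsf W|/r^2$. Since $N$ is Einstein, $\Delta_N\mathsf W=2(n-2)\mathsf W+\mathsf W*\mathsf W$. The maximum principle then gives
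\[
r_0^2:=\max|\mathsf W|\geq cn.
\]
On $N_0=\{r=r_0\}$, the maximum of $\phi_0$ is $1$. Let $x$ be a point where it is attained.

The function $\phi_j$ is homogeneous of degree $-k$, where $k=4+2j$. Thus, on $N_0$,
\[
\Delta_{N_0}\phi_j=\Delta\phi_j+k(n-2-k)r_0^{-2}\phi_j\geq\Delta\phi_j-C\phi_j.
\]
The cone is a static Ricci flow, so \eqref{eqn_phi} gives $\Delta_{N_0}\phi_0\geq2\phi_1-C$ and $\Delta_{N_0}\phi_1\geq2\phi_2-C\phi_1$. The maximum principle for $\phi_1+C'\phi_0$ yields $\phi_1\leq C$ on $N_0$. Then $\Delta_{N_0}\phi_2\geq-C\phi_2-C$, and the maximum principle for $\phi_2+C'\phi_1$ yields $\phi_2\leq C$. By homogeneity, $\phi_0,\phi_1,\phi_2\leq C$ on $\{r\geq r_0/2\}$.

Let $\chi$ be a fixed cutoff function of $r/r_0$, equal to $0$ for $r\leq r_0/2$ and to $1$ for $r\geq r_0$. As $r_0^2\geq cn$, we have $|\nabla\chi|+|\nabla^2\chi|+|\Delta\chi|\leq C$. Hence $\Delta(\chi^2\phi_0)\geq-C$, and $\int\chi^2\phi_0\,d\mu_{x,t}\geq1-Ct$. Apply Lemma \ref{lem_curv} on $M^\circ$ with $f=-\log p_t(x,\cdot)$ and with absolute $K$ and $L$. It shows that $\|\nabla^2f-g/t\|_{L^2(\mu_{x,t})}\geq c$ for $t\leq t_1$.
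\end{proof}

\section{Global analysis}\label{sec_4}

In this section $M$ is admissible, $x\in M^\circ$, and $X$ is Brownian motion started at $x$. Thus $X_t$ has law $\mu_{x,t}$. On a cone, the radial part of $X$ is a Bessel process of dimension $n\geq3$, so $X$ stays in $M^\circ$. We refer to \cite{Hsu02} for stochastic calculus on manifolds. The distance between two laws always means the total variation distance $\sup_E|\mathsf P(E)-\mathsf Q(E)|$.

\subsection{Brownian bridges}
Let $y,z\in M^\circ$. The bridge $Y$ from $y$ to $z$ of duration $T$ is the process whose law on $[0,r]$, for $r<T$, has density $p_{T-r}(Y_r,z)/p_T(y,z)$ with respect to Brownian motion from $y$. Given $X_a$ and $X_b$, both $X_{a+r}$ and $X_{b-r}$ are bridges of duration $b-a$.

Fix a measurable choice of orthonormal frames on $M^\circ$. Parallel transport of the frame at $Y_0$ identifies $T_{Y_r}M$ with $\R^n$. Let $W$ be the anti-development of $Y$, a path in $\R^n$ with $W_0=0$. When $Y$ is a Brownian motion, so is $W$, and given $Y_0$ the paths $Y|_{[0,r]}$ and $W|_{[0,r]}$ determine each other. By absolute continuity, the last statement also holds for bridges.

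Put $\tau=T-r$ and $\ell=\log p_\tau(\c\,,z)$, and define along the bridge
\[
\xi=\nabla\ell,\qquad\Sigma=I+\tau\nabla^2\ell,\qquad q=q_\tau(\,\cdot\,,z),\qquad\Phi=W+\tau\xi.
\]
In Euclidean space $\Sigma=0$, and $\Phi$ is constant and equal to the endpoint of $W$. In general, $B=W-\int\xi\,dr$ is a Brownian motion by Girsanov's theorem. Using $2\partial_\tau\ell=\Delta\ell+|\nabla\ell|^2$, It\^o's formula and the Bochner identities give
\begin{align}
d\ell&=\xi\cdot dB+\tfrac12|\xi|^2dr,\label{eqn_dl}\\
d\xi&=\nabla^2\ell\,dB+\tfrac12\Ric(\xi)\,dr,\label{eqn_dxi}\\
d\Phi&=\Sigma\,dB+\tfrac\tau2\Ric(\xi)\,dr,\label{eqn_dPhi}\\
d(\tau q)&=\tau\nabla q\cdot dB-\left(|\Sigma|^2+\tau^2\Ric(\xi,\xi)\right)dr.\label{eqn_dq}
\end{align}

\begin{lemma}\label{lem_bridge}
The bridge from $y$ to $z$ satisfies
\begin{equation}\label{eqn_energy}
\E\int_0^T\left(|\Sigma|^2+\tau^2\Ric(\xi,\xi)\right)dr\leq Tq_T(y,z).
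\end{equation}
For $T'<T$, the laws on $[0,T']$ of $W$ and of the Euclidean bridge from $0$ to $\Phi_0$ of duration $T$ are at distance at most
\[
\Prob\left(\int_0^{T'}R(Y_r)\,dr>1\right)+\sqrt{\frac{Tq_T(y,z)}{2(T-T')}}.
\]
\end{lemma}
\begin{proof}
By \eqref{eqn_liyau} and \eqref{eqn_dq}, the process $\tau q+\int_0^r(|\Sigma|^2+\tau^2\Ric(\xi,\xi))$ is a non-negative local martingale. This proves \eqref{eqn_energy}.

Let $\tilde\Phi$ be $\Phi$ stopped when $\int_0^rR$ first exceeds $1$. Since $\Ric\geq0$, we have $|\Ric(\xi)|^2\leq R\,\Ric(\xi,\xi)$. By \eqref{eqn_dPhi}, \eqref{eqn_energy} and the Cauchy--Schwarz inequality,
\[
\E|\tilde\Phi_r-\Phi_0|^2\leq2Tq_T(y,z).
\]

For a path $b$, let $\Gamma(b)$ be the solution of $dw=db+(\Phi_0-w)\,dr/\tau$ with $w_0=0$. Then $\Gamma(B)$ is the Euclidean bridge in the statement. Put $\tilde B=B+\int(\tilde\Phi-\Phi_0)\,dr/\tau$. Since $dW=dB+(\Phi-W)\,dr/\tau$, we have $W=\Gamma(\tilde B)$ on $[0,T']$ whenever $\int_0^{T'}R\leq1$.

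The relative entropy of the law of $\tilde B|_{[0,T']}$ with respect to Wiener measure is at most half the expected energy of its drift \cite{Leh13}. It is thus at most $Tq_T(y,z)/(T-T')$. The result follows from Pinsker's inequality.
\end{proof}

The next two lemmas bound both error terms by the volume deficit alone.

\begin{lemma}\label{lem_average}
For $0\leq a<b$,
\[
\int_a^b\frac{\E\,q_{b-s}(X_s,X_b)}{2(b-s)}\,ds\leq\eps,\qquad\int_a^b\frac{\E\,q_{s-a}(X_s,X_a)}{2(s-a)}\,ds\leq\eps.
\]
\end{lemma}
\begin{proof}
Let $Y_r$ be $X_{a+r}$ or $X_{b-r}$, and let $T=b-a$. We use the notation above with $z=Y_T$, and take expectations over the endpoints too. Up to order, $(Y_r,Y_T)$ consists of two values of $X$ at times $\tau$ apart. Now $q+\tau|\xi|^2=n+2\tau\,\partial_\tau p_\tau/p_\tau$, and $\int\partial_\tau p_\tau=0$. Both terms on the left are non-negative, so both are integrable, and
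\begin{equation}\label{eqn_fisher}
\tau\,\E|\xi|^2=n-\E q\leq n.
\end{equation}
In particular, the stochastic integral in \eqref{eqn_dl} has mean zero. The function $h(r)=\E\ell+\frac n2\log(2\pi e\tau)$ therefore satisfies $h'=-\E q/2\tau$. By \eqref{eqn_entropy} and the symmetry of $p$, it takes values in $[0,\eps]$. Integrating in $r$ gives the two inequalities.
\end{proof}

\begin{lemma}\label{lem_scalar}
For $0<\alpha<\beta$, we have $\Prob\left(\int_\alpha^\beta R(X_s)\,ds>1\right)\leq13\eps\beta/\alpha$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem_average}, there is $a\in(0,\alpha)$ such that $\bar q:=\E\,q_{2\beta-a}(X_a,X_{2\beta})\leq4\eps\beta/\alpha$. Let $Y_r=X_{a+r}$ and $T=2\beta-a$. Define matrices $Q_r$ by $Q'=-\frac12Q\,\Ric$ and $Q_0=I$. The singular values of $Q_r$ lie in $[0,1]$, and $(\det Q_r)^2=\exp(-\int_0^rR)$. Hence
\begin{equation}\label{eqn_Q}
n-|Q_r|^2\geq1-\exp\left(-\int_0^rR\right).
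\end{equation}

Put $\Psi_r=\tau Q\xi+\int_0^rQ\,dW$. The integral is defined pathwise, because $Q$ is $C^1$. Condition on the endpoints of $Y$. By \eqref{eqn_dxi}, $d\Psi=Q\Sigma\,dB$, so $\Psi$ is a square-integrable martingale by \eqref{eqn_energy}. Using \eqref{eqn_fisher}, we get
\[
\E|\Psi_r|^2\geq\E|\Psi_0|^2=T(n-\bar q).
\]
Without the conditioning, $W$ is a Brownian motion and $Q$ is adapted to it. Thus $\E|\int_0^rQ\,dW|^2=\E\int_0^r|Q|^2$. Also $\E|\tau Q\xi|^2\leq n\tau$. Letting $r\to T$, we find
\[
\E\int_0^T(n-|Q_r|^2)\,dr\leq T\bar q\leq8\eps\beta^2/\alpha.
\]
On the event in the statement, \eqref{eqn_Q} shows that the integrand is at least $1-e^{-1}$ on $[\beta-a,T]$. This interval has length $\beta$, and $8/(1-e^{-1})<13$.
\end{proof}

\subsection{The three-scale inequality}
From now on, $A=10^4$. Let $Z$ be either of the two Markov processes
\[
Z_s=X_s\quad\text{(forward case)},\qquad Z_s=X_{1/s}\quad\text{(backward case)},\qquad s>0.
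\]
For a function $u$ and $0<s\leq t$, put
\[
V(s)=\E\left(\E[u(Z_t)\mid Z_s]^2\right).
\]
In the forward case, $V(s)=\|P_{t-s}u\|^2_{L^2(\mu_{x,s})}$. The backward case concerns the adjoint operator. On $\R^n$, both are power series in $s$ with non-negative coefficients. We show that this remains nearly true on $M$.

\begin{lemma}\label{lem_series}
Assume $\psi:=3A\sqrt\eps+13A^2\eps\leq1$. Let $t=1$ and $|u|\leq1$. There are $\eta\in(0,A^{-2}]$ and a summable sequence $a_k\geq0$ such that
\[
\left|V(s)-\sum_{k\geq0}a_k\rho(s)^k\right|\leq13\sqrt\psi\quad\text{for }\eta\leq s\leq\tfrac12,\qquad\text{where }\rho(s)=\frac{s-\eta}{\frac12-\eta}.
\]
\end{lemma}
\begin{proof}
We first record a general fact. Suppose two laws $\mathsf P,\mathsf Q$ are at distance at most $\psi$, and $|F|\leq1$. Let $F_{\mathsf P}$ and $F_{\mathsf Q}$ be versions, bounded by $1$, of the conditional expectations of $F$ on the same $\sigma$-algebra. Since $F_{\mathsf Q}$ minimizes the squared error under $\mathsf Q$,
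\begin{equation}\label{eqn_stability}
\|F_{\mathsf P}-F_{\mathsf Q}\|^2_{L^2(\mathsf P)}=\E_{\mathsf P}(F-F_{\mathsf Q})^2-\E_{\mathsf P}(F-F_{\mathsf P})^2\leq8\psi.
\end{equation}

Next we choose $\eta$, using Lemma \ref{lem_average}. In the forward case, take $\eta\in[A^{-2}/2,A^{-2}]$ with $\E\,q_{1-\eta}(X_\eta,X_1)\leq4A^2\eps$. Set $Y_r=X_{\eta+r}$ and $r(s)=s-\eta$. In the backward case, take $b\in[A^2,2A^2]$ with
\[
\E\,q_{b-1}(X_b,X_1)+\E\,q_b(X_b,x)\leq8\eps.
\]
Set $\eta=1/b$, $Y_r=X_{b-r}$ and $r(s)=b-1/s$.

In both cases $Z_s=Y_{r(s)}$. Put $T=r(1)$ and $T'=r(1/2)$, and let $\cF_r$ be generated by $Y_0$ and $W|_{[0,r]}$. By the Markov property, $V(s)=\E(\E[u(Y_T)\mid\cF_{r(s)}]^2)$. Lemma \ref{lem_scalar} gives $\Prob(\int_0^{T'}R(Y_r)\,dr>1)\leq13A^2\eps$. Averaging Lemma \ref{lem_bridge} over the endpoints, we obtain two comparisons.
\begin{enumerate}
\item[(a)] The law of $(Y_0,Y_T,W|_{[0,T']})$ is within $\psi$ of a law $\mathsf Q$ under which, given $(Y_0,Y_T)$, the path $W$ is a Euclidean bridge of duration $T$.
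\item[(b)] The law of $(Y_0,W|_{[0,T']})$ is within $\psi$ of a law $\mathsf Q'$ under which, given $Y_0$, the path $W$ is a Euclidean Brownian motion (forward case) or a Euclidean bridge of duration $b$ (backward case).
\end{enumerate}
In the forward case (b) is exact. In the backward case it comes from the bridge from $X_b$ to $x$.

Under $\mathsf Q$, given $(Y_0,Y_T,W_{T'})$, the path $W|_{[0,T']}$ is the Euclidean bridge from $0$ to $W_{T'}$. This law does not involve $Y_T$. Therefore
\[
\E_{\mathsf Q}[u(Y_T)\mid\cF_{T'}]=v(Y_0,W_{T'})
\]
for some function $v$ with $|v|\leq1$. Put $v_s=\E_{\mathsf Q'}[v\mid\cF_{r(s)}]$. Applying \eqref{eqn_stability} to (a) and then to (b) gives $\|\E[u(Y_T)\mid\cF_{r(s)}]-v_s\|_{L^2}\leq2\sqrt{8\psi}$. Hence
\[
\left|V(s)-\E_{\mathsf Q'}v_s^2\right|\leq4\sqrt{8\psi}+\psi\leq13\sqrt\psi.
\]

Under $\mathsf Q'$ and given $Y_0$, the coordinates of $W$ are independent Gaussian Markov processes. The squared correlation between times $r=r(s)$ and $T'$ is $r/T'$ in the forward case and $r(b-T')/(T'(b-r))$ in the backward case. Both equal $\rho(s)$. Expand $v(Y_0,\cdot)$ in the Hermite polynomials of the normalized vector $W_{T'}$, and let $a_k$ be the mean square of the component of degree $k$. Mehler's formula gives $\E_{\mathsf Q'}v_s^2=\sum a_k\rho(s)^k$.
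\end{proof}

\begin{proposition}\label{prop_three}
Assume $\eps\leq A^{-44}$. In both cases, for every $t>0$ and every $u$ with $V(t)<\infty$,
\begin{equation}\label{eqn_three}
V(t/A)\leq2A\,V(t/A^2)+40A^{-2}\,V(t).
\end{equation}
Consequently,
\begin{equation}\label{eqn_improve}
V(t)\leq A^{3/2}V(t/A)\quad\Longrightarrow\quad V(t/A)\leq4A\,V(t/A^2).
\end{equation}
\end{proposition}
\begin{proof}
Rescale so that $t=3$ and $V(3)=1$. Put $u_1(Z_1)=\E[u(Z_3)\mid Z_1]$. Then $\E u_1^4\leq1$. In the forward case, this is \eqref{eqn_hyper} with $(a,b)=(2,4)$. In the backward case, it is the dual of \eqref{eqn_hyper} with $(a,b)=(4/3,2)$.

Truncate $u_1$ at the levels $\pm\Lambda$, where $\Lambda=4A^3$. This changes $u_1$ by at most $1/\Lambda$ in $L^2$, and so changes $V(s)$ by at most $2/\Lambda$ for $s\leq1$. Since $\psi\leq A^{-20}$, Lemma \ref{lem_series} provides a series $G(s)=\sum a_k\rho(s)^k$ with $a_k\geq0$ and
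\[
|V-G|\leq2/\Lambda+13\Lambda^2A^{-10}\leq A^{-3}\qquad\text{on }[\eta,1/2].
\]

Let $\rho_1=\rho(3/A)$ and $\rho_2=\rho(3/A^2)$. Then $1\leq\rho_1/\rho_2\leq2A$ and $\rho_1\leq6/A$. Treating the terms with $k\leq1$ and $k\geq2$ separately, we get
\[
G(3/A)\leq2A\,G(3/A^2)+36A^{-2}G(1/2).
\]
As $V(1/2)\leq1$ and $(2A+2)A^{-3}\leq4A^{-2}$, this proves \eqref{eqn_three}. Under the hypothesis of \eqref{eqn_improve}, the last term in \eqref{eqn_three} is at most $0.4\,V(t/A)$ and can be absorbed.
\end{proof}

Since $4A<A^{5/4}<A^{3/2}$, the implication \eqref{eqn_improve} can be iterated toward smaller $s$.

\section{Asymptotics}\label{sec_5}

Throughout Sections \ref{sub_harm}--\ref{sub_proper}, $M$ is admissible and $\eps\leq A^{-44}$. The threshold is now fixed, so we are free to use compactness in the given dimension.

\subsection{Harmonic functions of slow growth}\label{sub_harm}
Let $\cH(M)$ be the space of continuous functions $u$ such that $u=O(d(x,\cdot)^{5/4})$ at infinity and $P_tu=u$ for all $t$. Its elements are smooth and harmonic on $M^\circ$.

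\begin{lemma}\label{lem_doubling}
Let $u\in\cH(M)$ and $y\in M^\circ$, and put $V_y(t)=\int(u-u(y))^2d\mu_{y,t}$. Then
\begin{equation}\label{eqn_doubling}
V_y(At)\leq4A\,V_y(t)\qquad\text{for all }t>0.
\end{equation}
If $u$ is not constant, then $\nabla u(y)\neq0$. In particular, $\dim\cH(M)\leq n+1$.
\end{lemma}
\begin{proof}
We may assume that $u$ is not constant, so that $V_y>0$. By \eqref{eqn_gauss}, $V_y(t)=O(t^{5/4})$ as $t\to\infty$. For a given $t$, there are thus arbitrarily large $k$ with $V_y(A^kt)\leq A^{3/2}V_y(A^{k-1}t)$. Iterating \eqref{eqn_improve} in the forward case gives \eqref{eqn_doubling}.

It follows that $V_y(A^{-k})\geq(4A)^{-k}V_y(1)$. If $\nabla u(y)=0$, then $|u-u(y)|=O(d(y,\cdot)^2)$ on all of $M$. This gives $V_y(t)=O(t^2)$ as $t\to0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop_exist}
We have $\dim\cH(M)=n+1$. If $1,u_1,\dots,u_n$ is a basis, then $F=(u_1,\dots,u_n)$ is a local diffeomorphism from $M^\circ$ to $\R^n$.
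\end{proposition}
\begin{proof}
By Lemma \ref{lem_doubling}, it is enough to find $n$ functions in $\cH(M)$ that are independent modulo constants. Fix $x\in M^\circ$ and write $\mu_t=\mu_{x,t}$. For a non-zero $v\in T_xM$, define
\[
w_t(z)=\frac{\nabla_vp_t(x,z)}{p_t(x,z)},\qquad I(t)=\int w_t^2\,d\mu_t,
\]
where the derivative acts on $x$. The function $w_t$ has mean zero. Differentiating the semigroup identity gives $\E[w_s(X_s)\mid X_t]=w_t(X_t)$ for $s<t$. By \eqref{eqn_gauss}, $I(t)\leq C_n|v|^2/t$. Also $I(t)>0$ for small $t$, because $\int\varphi w_t\,d\mu_t=\nabla_vP_t\varphi(x)\to\nabla_v\varphi(x)$ for every test function $\varphi$.

Hence there are arbitrarily large $k$ with $0<I(A^{-k})\leq A^{3/2}I(A^{1-k})$. We now iterate \eqref{eqn_improve} in the \emph{backward} case, where $V(s)=I(1/s)$. This yields
\begin{equation}\label{eqn_score}
0<I(A^k)\leq4A\,I(A^{k+1})\qquad\text{for all }k\in\mathbb Z.
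\end{equation}

Let $T=A^j$ with $j\geq1$. Put $u(\cdot,s)=P_{T-s}w_T$ and $V(s)=\int u(\cdot,s)^2d\mu_s$. Then
\[
V(T)=I(T)=\E\left[w_{T/A}(X_{T/A})\,w_T(X_T)\right]\leq I(T/A)^{1/2}\,V(T/A)^{1/2}.
\]
Together with \eqref{eqn_score}, this gives $V(T)\leq4A\,V(T/A)$. Iterating \eqref{eqn_improve} in the \emph{forward} case, we obtain
\begin{equation}\label{eqn_growth}
0<V(A^k)\leq(4A)^kV(1)\qquad(0\leq k\leq j).
\end{equation}

As $v$ varies, the functions $u$ therefore fill out an $n$-dimensional space on which $V(1)$ is a positive definite quadratic form. Choose an orthonormal basis $u_{j,1},\dots,u_{j,n}$. Let $t=A^k$ with $0\leq k\leq j$. By \eqref{eqn_growth} and \eqref{eqn_pointwise},
\[
|u_{j,i}|+\sqrt t\,|\nabla u_{j,i}|+t|\partial_su_{j,i}|\leq C_nt^{5/8}\qquad\text{on }B(x,\sqrt t)\times[0,t/2].
\]
A subsequence converges locally uniformly as $j\to\infty$. Letting $k\to\infty$ shows that the limits $u_i$ are independent of $s$, and that they grow at most like $d(x,\cdot)^{5/4}$.

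For each $t$, the functions $u_{j,i}(\cdot,t)$ are bounded in $L^2(\mu_t)$, so they converge weakly. The function $p_t(y,\cdot)/p_t(x,\cdot)$ lies in $L^2(\mu_t)$ for every $y$, by \eqref{eqn_gauss}. Passing to the limit in $P_tu_{j,i}(\cdot,t)=u_{j,i}(\cdot,0)$ gives $u_i\in\cH(M)$. Finally, the functions $u_{j,i}(\cdot,1)$ are bounded in $L^4(\mu_1)$ by \eqref{eqn_hyper} and \eqref{eqn_growth}. Thus $u_1,\dots,u_n$ are orthonormal and have mean zero in $L^2(\mu_1)$.
\end{proof}

\subsection{Cones}

\begin{lemma}\label{lem_sphere}
If $M$ is a cone, then its link $N$ is diffeomorphic to $\Sp^{n-1}$.
\end{lemma}
\begin{proof}
Let $u\in\cH(M)$, and expand it in eigenfunctions $\varphi$ of $N$. Since $u$ is harmonic and bounded near the vertex, each coefficient is a multiple of $r^d$, where $d\geq0$ and $d(d+n-2)$ is the eigenvalue. The growth bound forces $d\leq5/4$, so the sum is finite. The space $\cH(M)$ is invariant under dilations, so it contains the homogeneous components of $u$. In Proposition \ref{prop_exist} we may therefore take
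\[
F=(r^{d_1}\varphi_1,\dots,r^{d_n}\varphi_n),\qquad d_i>0.
\]

The $\varphi_i$ have no common zero, because $\partial_rF$ never vanishes. Thus $F$ is a local diffeomorphism into $\R^n\setminus\{0\}$. It carries the dilations of $M^\circ$ to the action of $\mathrm{diag}(r^{d_1},\dots,r^{d_n})$. Each orbit of this action meets the unit sphere once, and transversally. Passing to orbit spaces, we get a local diffeomorphism $N\to\Sp^{n-1}$. Since $N$ is closed and $n-1\geq2$, it is a diffeomorphism.
\end{proof}

\subsection{Complete manifolds}\label{sub_proper}

\begin{lemma}\label{lem_proper}
If $M$ is smooth, then the map $F$ of Proposition \ref{prop_exist} is a diffeomorphism onto $\R^n$.
\end{lemma}
\begin{proof}
A proper local diffeomorphism is a covering map, so it suffices to show that $F$ is proper. Let $\mathcal L$ be the class of pointed Gromov--Hausdorff limits of rescalings of $M$, with arbitrary base points. It contains $M$ and is closed under taking tangent cones. Define $\cH(M')$ for $M'\in\mathcal L$ as before.

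By convergence of heat kernels, the forward inequality \eqref{eqn_three} holds at every point of $M'$ for $u\in C_c(M')$. By density, it holds whenever $V(t)<\infty$. Hence \eqref{eqn_doubling} holds for every $u\in\cH(M')$ and $y\in M'$.

This lets us pass spaces of functions to limits. Let $E\subset\cH(M')$ be a finite-dimensional space of functions that vanish at $y$, and suppose $(M',r_j^{-1}d,y)\to(M'',y'')$. Choose bases of $E$ that are orthonormal in $L^2(\mu_{y,r_j^2})$. By \eqref{eqn_doubling} and \eqref{eqn_pointwise}, in the rescaled distance they are bounded by $C_n(1+d(y,\cdot))^{5/4}$ and are locally uniformly Lipschitz. A subsequence converges locally uniformly. By \eqref{eqn_gauss}, the limits are orthonormal elements of $\cH(M'')$ that vanish at $y''$. We thus obtain a space of the same dimension as $E$ on $M''$.

Every $M'\in\mathcal L$ has a point with tangent cone $\R^n$ \cite{CC97}, and $\cH(\R^n)$ consists of the affine functions. Therefore
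\begin{equation}\label{eqn_dim}
\dim\cH(M')\leq n+1\qquad\text{for all }M'\in\mathcal L.
\end{equation}

Normalize $F(x)=0$, and suppose that $F(y_j)$ is bounded while $r_j=d(x,y_j)\to\infty$. After passing to a subsequence, $(M,r_j^{-1}d,x)$ converges to a metric cone $M'$ with vertex $o$ \cite{CC96}, and $y_j\to y\neq o$. Let $u=\langle a,F\rangle$ have norm one in $L^2(\mu_{x,r_j^2})$. Then $|\nabla u(x)|\leq C_n/r_j$ by \eqref{eqn_pointwise}. Since $dF_x$ is invertible, $|a|=O(1/r_j)$, and so $u(y_j)=O(1/r_j)$. Passing the span of the components of $F$ to the limit, we get an $n$-dimensional space $E'\subset\cH(M')$ whose elements vanish at both $o$ and $y$.

By \eqref{eqn_dim}, $E'=\{u\in\cH(M'):u(o)=0\}$. This space is invariant under dilations, so its elements vanish on the whole ray from $o$ through $y$. In a tangent cone $M''$ at $y$, the ray becomes a line, and $M''$ splits along it \cite{CC96}. Passing $E'$ to $M''$, we get $n$ independent elements of $\cH(M'')$ that vanish on this line. The constants and the splitting coordinate also lie in $\cH(M'')$. Hence $\dim\cH(M'')\geq n+2$, which contradicts \eqref{eqn_dim}.
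\end{proof}

\subsection{Proofs of the main theorems}
We take $\eps_0\leq A^{-44}=10^{-176}$, and decrease it below to meet finitely many absolute conditions.

\begin{proof}[Proof of Theorem \ref{thm_1}]
Part (1) follows from Proposition \ref{prop_flow} once $C\sqrt{\eps_0}\leq1/2$. Applying it on $[-T,0]$ and letting $T\to\infty$, we see that a complete ancient flow of bounded curvature with $\nu\geq-\eps_0$ at all times is flat.

For (2), suppose that $\Ric+\nabla^2f=\lambda g$ with $\lambda\geq0$ and $\nu(g)\geq-\eps_0$. Put $\rho=1+d(x_0,\cdot)$. Since $R\geq0$ by \cite{Che09} and $R+|\nabla f|^2-2\lambda f$ is constant, we have $|\nabla f|\leq\beta\rho$ for some $\beta>0$. The soliton generates the ancient flow $g(t)=(1-2\lambda t)\varphi_t^*g$, $t\leq0$, where $\varphi_t$ is the flow of $\nabla f/(1-2\lambda t)$. The entropy $\nu$ is constant along it. If the curvature is bounded, then $g$ is flat.

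Suppose instead that $Q=|\Rm|$ is unbounded. Given $j$, start at a point $y$ with $Q(y)\geq j^4$. If the ball $B(y,j\rho(y)Q(y)^{-1/2})$ contains a point where $Q>4Q(y)$, move to that point and repeat. The product $\prod_i(1+2^{-i}/j)$ converges, so the points stay in a compact set and the process stops. We obtain $y_j$ with $Q_j=Q(y_j)\geq j^4$ and $Q\leq4Q_j$ on $B_j=B(y_j,j\rho(y_j)Q_j^{-1/2})$.

On $B_j$ we have $|\nabla f|\leq2\beta\rho(y_j)$. Trajectories of $\varphi_t$ that start in the concentric ball of half the radius thus stay in $B_j$ for $-jQ_j^{-1/2}/4\beta\leq t\leq0$. So the flows $Q_jg(t/Q_j)$ have $|\Rm|\leq4$ on backward parabolic neighborhoods of $y_j$ whose size tends to infinity. They are uniformly non-collapsed by \cite{Per02}. By Hamilton's compactness theorem \cite{Ham95}, a subsequence converges to a complete non-flat ancient flow of bounded curvature. The bound $\nu\geq-\eps_0$ passes to the limit, a contradiction.
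\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_2}]
Part (1) is Lemma \ref{lem_proper}. For (2), the sharp logarithmic Sobolev inequality of \cite{BKT24} gives $\nu(g)\geq\log\theta\geq-\eps_0$. A Ricci-flat metric is a steady soliton, so $g$ is flat by Theorem \ref{thm_1}. By (1), $M$ is simply connected, and hence isometric to $\R^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_3}]
The cone $M$ over $N$ is admissible, with $\eps\leq\eps_0$. Part (1) is Lemma \ref{lem_sphere}.

For (2), the cone is Ricci-flat. Suppose it is not flat, and let $x$ be given by Proposition \ref{prop_cone}. By Lemma \ref{lem_average}, there is $b\in[t_1,2t_1]$ with $\E\,q_b(X_b,x)\leq4\eps$. Apply \eqref{eqn_energy} to the bridge from $X_b$ to $x$, and average over $X_b$. We obtain
\[
ct_1^3\leq\int_0^{b}\int\left|g+t\nabla^2\log p_t(x,\cdot)\right|^2d\mu_{x,t}\,dt\leq8t_1\eps_0.
\]
This is false if $\eps_0$ is a sufficiently small absolute constant. Therefore $N$ has constant curvature one. It is simply connected by (1), so it is isometric to $\Sp^n$.
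\end{proof}

\end{document}
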